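\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.4cm]{geometry}
\numberwithin{equation}{section}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[lemma]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\bl}{{\boldsymbol\lambda}}
\newcommand{\bn}{{\mathbf n}}
\newcommand{\ba}{{\mathbf a}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\noindent{\LARGE\bf $T_N$ partition functions, general $W_N$ vertex operators\\[1mm] and the Riemann--Hilbert problem in arbitrary rank}
\vspace{6mm}
\begin{center}
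Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\noindent We prove that the topological vertex partition function of the $T_N$ geometry has a four-dimensional limit for every $N$ and every real negative ratio $\epsilon_1/\epsilon_2$. The limit defines a three-point conformal block of the $W_N$ algebra with three arbitrary highest weights, central charge $c\le N-1$, and $(N-1)(N-2)/2$ internal parameters. For $c=N-1$ its Fourier transform in these parameters converges and solves the Riemann--Hilbert problem for rank $N$ Fuchsian systems with three singular points and generic monodromy. The Fourier series vanishes exactly where the problem has no solution, and elsewhere the fundamental matrix is a limit of explicit sums of Cauchy products. This provides the missing building block in the Fredholm determinant and series representations of Schlesinger tau functions of arbitrary rank.
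\end{abstract}

\section{Introduction}
\subsection{Motivation and some results}

The rank $N$ Fuchsian system with three singular points,
\begin{equation}\label{fuchs}
\partial_z\Phi=\Phi\Bigl(\frac{A_0}{z}+\frac{A_1}{z-1}\Bigr),
\end{equation}
is the elementary piece of isomonodromy theory. Gavrylenko and Lisovyy \cite{GL} wrote the tau function of a generic Fuchsian system as a Fredholm determinant, and as a sum over Young diagrams, in terms of solutions of \eqref{fuchs}, one for each pair of pants. For $N=2$ these solutions are hypergeometric, and one obtains Nekrasov sums for the Painlev\'e VI and Garnier tau functions. For $N\ge3$ the system \eqref{fuchs} has $(N-1)(N-2)$ accessory parameters. To represent its solutions by series or integrals, and to describe the Riemann--Hilbert map, is the first open problem listed in \cite[Subsection 1.4]{GL}. The rigid case, where $A_1$ has rank one up to a scalar, is treated in \cite{GIL1,GIL2}.

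The same obstacle is known under two other names. In conformal field theory, the Ward identities of the $W_N$ algebra do not determine a vertex operator with generic weights. For $c=N-1$ such an operator can be defined through \eqref{fuchs} \cite{Gav,GM}, but this presupposes the solution of the Riemann--Hilbert problem. In gauge theory, a pair of pants corresponds to the theory $T_N$, which has no Lagrangian for $N\ge3$. Its five-dimensional lift \cite{BBT} does have an explicit partition function, depending on the radius $R$ of the fifth dimension \cite{KPW,BMPTY,MP}. These papers propose that the limit $R\to0$ produces general $W_N$ three-point functions, and \cite{GL} suggests a relation of $T_N$ to \eqref{fuchs}. We are led to ask:
\begin{itemize}
\item[(?)] \emph{Does the $T_N$ partition function have a four-dimensional limit, and does this limit give the general $W_N$ vertex operator and the general solution of \eqref{fuchs}?}
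\end{itemize}
The difficulty is that all instanton counting parameters tend to $1$, the boundary of convergence, so that the limit cannot be taken term by term. It has been studied for $N=2$, where the sum is an infinite product \cite{KPW,CPT}, and for special parameters at which it factorizes \cite{IMP} or truncates to Dotsenko--Fateev integrals \cite{AHS}. Convergence theorems for four-dimensional quiver sums, such as \cite{LF}, concern the weak coupling region. We answer the question for all $N$ and all real $c\le N-1$.

Fix $N\ge2$ and $b>0$, and put $Q=b-b^{-1}$. The equivariant parameters are $\epsilon_1=b$, $\epsilon_2=-b^{-1}$. Take three vectors $\theta_0,\theta_1,\theta_\infty\in\mathfrak h=\{\theta\in\C^N:\sum\theta_k=0\}$ and set
\[
d=-\theta_0-\theta_\infty,\qquad \gamma=\tfrac12(\theta_\infty-\theta_0),\qquad \rho_k=\tfrac{N+1}2-k .
\]
Let $\sigma=(\sigma_{k,i})_{1\le i\le k\le N}$ be a triangular array of complex numbers with
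\[
\sigma_{N,i}=\theta_{1,i},\qquad \sigma_{k,1}+\dots+\sigma_{k,k}=d_1+\dots+d_k .
\]
It has $(N-1)(N-2)/2$ free entries. Write $[x]=\frac2R\sinh\frac{Rx}2$ and, for Young diagrams $\lambda,\lambda'$,
\[
\mathsf N_{\lambda\lambda'}(x)=\prod_{\square\in\lambda}\bigl[x+b(a_\lambda(\square)+1)+b^{-1}l_{\lambda'}(\square)\bigr]\prod_{\square\in\lambda'}\bigl[x-b\,a_{\lambda'}(\square)-b^{-1}(l_\lambda(\square)+1)\bigr].
\]
A \emph{configuration} $\bl=(\lambda_{k,i})$ is a triangular array of Young diagrams with $\lambda_{N,i}=\emptyset$. Let $n_k$ be the number of boxes at level $k$, that is, in $\lambda_{k,1},\dots,\lambda_{k,k}$. The weight of $\bl$ is
\begin{equation}\label{weight}
w_R(\bl)=\prod_{k=1}^{N-1}(-\mathfrak q_k)^{n_k}\,
\frac{\prod_{i\le k,\,j\le k+1}\mathsf N_{\lambda_{k,i}\lambda_{k+1,j}}(\sigma_{k,i}-\sigma_{k+1,j}-Q/2)}{\prod_{i,j\le k}\mathsf N_{\lambda_{k,i}\lambda_{k,j}}(\sigma_{k,i}-\sigma_{k,j})},
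\qquad \mathfrak q_k=e^{-R(\gamma_k-\gamma_{k+1})}.
\end{equation}
Up to notation and a perturbative prefactor, $\sum_\bl w_R(\bl)$ is the $T_N$ partition function of \cite{BMPTY,MP}.

The box in row $r$ and column $s$ of $\lambda_{k,i}$ has the \emph{content} $\phi=\sigma_{k,i}+b(s-\frac12)-b^{-1}(r-\frac12)$. With $\wp(u)=\bigl(2\sinh\frac u2\bigr)^{-2}$, attach to $\bl$ the currents
\begin{equation}\label{current}
J_k(u)=-\gamma_k+\frac{d_k}2\coth\frac u2+R\sum_{\text{level }k}\wp(u-R\phi)-R\sum_{\text{level }k-1}\wp(u-R\phi),\qquad k=1,\dots,N .
\end{equation}
They live on the cylinder $\C/2\pi i\Z$, with $z=e^u$. For a function $F$ of the configuration put
\begin{equation}\label{average}
\la F\ra_R=R^{-\kappa}\sum_\bl w_R(\bl)F(\bl),\qquad
\kappa=\Delta(\theta_1)-\Delta(d+Q\rho),\qquad \Delta(\theta)=\tfrac12(\theta,\theta)-\tfrac12Q^2(\rho,\rho).
\end{equation}
We call the parameters \emph{admissible} if, for all $k<N$ and $i\ne j$,
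\begin{equation}\label{adm}
\Re(\theta_{0,k+1}-\theta_{0,k})>-\delta_0,\qquad \Re(\theta_{\infty,k}-\theta_{\infty,k+1})>-\delta_0,\qquad
\sigma_{k,i}-\sigma_{k,j}\notin\overline{b\Z+b^{-1}\Z}.
\end{equation}
Here $\delta_0=\delta_0(b,N)>0$ is given by Proposition~\ref{apriori}. The first two conditions can always be met by permuting the components of $\theta_0$ and $\theta_\infty$, which does not change the highest weights.

\begin{thmA}
Let the parameters be admissible.
\begin{enumerate}
\item[(i)] For small $R>0$ the series $\la1\ra_R$ converges absolutely. The limit
$\mathcal Z(\sigma)=\lim_{R\to0}\la1\ra_R$
exists locally uniformly in $(\theta_0,\theta_1,\theta_\infty,\sigma)$. It is holomorphic, and does not vanish identically on any component of the admissible domain.
\item[(ii)] The limit $\la F\ra=\lim_{R\to0}\la F\ra_R$ exists for every polynomial $F$ in the currents $J_k$ and their derivatives, evaluated at points with $z\notin\R_{\ge0}$.
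\item[(iii)] Regard $\la F\ra$ as the expectation of a normally ordered product of free bosonic currents. Then the $W_N$ currents satisfy the Ward identities \eqref{ward} of a three-point conformal block with highest weights $\theta_0,\theta_1,\theta_\infty$ at $z=0,1,\infty$ and central charge $c=(N-1)\bigl(1-N(N+1)Q^2\bigr)$.
\end{enumerate}
\end{thmA}

Now let $b=1$ and $\Theta_\nu=\diag\theta_\nu$. A generic monodromy representation of \eqref{fuchs} has a basis in which $M_0$ is upper triangular with diagonal $e^{2\pi i\Theta_0}$, and $M_\infty$ is lower triangular with diagonal $e^{2\pi i\Theta_\infty}$. Define $\sigma$ by requiring that the upper left $k\times k$ block of $M_\infty M_0$ have eigenvalues $e^{-2\pi i\sigma_{k,i}}$. Together with the twists $\zeta_{k,i}\in\C^*$ of Subsection~\ref{secmon}, these numbers parameterize the monodromy. We assume that
\begin{equation}\label{gen}
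\begin{gathered}
\Re\theta_{0,1}<\dots<\Re\theta_{0,N},\qquad \Re\theta_{\infty,1}>\dots>\Re\theta_{\infty,N},\\
\text{the entries of each of }\theta_0,\ \theta_\infty,\ \sigma\text{ are pairwise distinct modulo }\Z .
\end{gathered}
\end{equation}
Let $\mathfrak L$ be the lattice of integer arrays $\bn=(n_{k,i})_{i\le k<N}$ whose rows have zero sum.

\begin{thmB}
Under the conditions \eqref{gen}, the Fourier series
\begin{equation}\label{kyiv}
\tau=\sum_{\bn\in\mathfrak L}\zeta^{\bn}\,\mathcal N_\bn(\sigma)\,\mathcal Z(\sigma+\bn)
\end{equation}
converges absolutely for all $\zeta$. Here $\mathcal N_\bn$ is the finite product of gamma functions \eqref{Nn}. A system \eqref{fuchs} with exponents $\Theta_0,\Theta_1,\Theta_\infty$ and monodromy $(\sigma,\zeta)$ exists if and only if $\tau\ne0$. In this case it is given by
\[
\Phi=e^{-\gamma u}\bigl(2\sinh\tfrac u2\bigr)^{d}\,\Psi(u),\qquad \Psi=\lim_{R\to0}\Psi_R,\qquad
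A_0=\Psi(-\infty)^{-1}\Theta_0\Psi(-\infty),\qquad A_1=-A_0-\Theta_\infty .
\]
Here $0<\Im u<2\pi$, and $\Psi_R$ is the ratio \eqref{PsiR} of two absolutely convergent sums of Cauchy products. One has $\Psi_R=\Psi+O(R)$, also at $u=-\infty$.
\end{thmB}

Combined with \cite{GL}, Theorem B makes the Schlesinger tau function explicit for generic monodromy in every rank (Corollary~\ref{cornpt}). For $N=2$, $b=1$ there is no Fourier sum, and the known product formula for $\sum w_R$ gives
\[
\mathcal Z=\frac{G(1+t+\theta_{1,1})\,G(1+t-\theta_{1,1})}{G(1+t+d_1)\,G(1+t-d_1)},\qquad t=\gamma_1-\gamma_2,
\]
where $G$ is the Barnes function.

The proof of Theorem A rests on a renormalization group equation. To leading order, the operator $R\partial_R$ acts on the sum as a Virasoro generator, and a Ward identity replaces this generator by the number $\kappa$. The remainder is smaller by a factor of $R$, but involves observables of higher degree. The resulting hierarchy does not close, and the sum of absolute values is bounded only by $\exp\bigl(C\log^3\frac1R\bigr)$. We show that this weak bound is enough to truncate the hierarchy at degree $\log^4\frac1R$.

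Several tools are borrowed. The cancellation of poles is Nekrasov's $qq$-character identity \cite{Nek,KP}, and its higher versions come from the deformed Miura transformation \cite{AKOS}. The energy estimate is modelled on \cite{NO}. The improvement of a priori bounds by discrete loop equations appears, for positive measures, in \cite{BGG}. Section~\ref{secsd} uses discrete Riemann--Hilbert problems \cite{Bor}, nonlinear steepest descent \cite{DZ}, and Gelfand--Zeitlin coordinates \cite{KW}.

\subsection{Notation}
Arm and leg lengths $a_\lambda(\square)$, $l_\lambda(\square)$ are extended to boxes outside $\lambda$ as in \cite{GL}, and $|\bl|=\sum_k n_k$. We write $\Z'=\Z+\frac12$, denote the standard bilinear form on $\C^N$ by $(\cdot,\cdot)$, and identify vectors with diagonal matrices. Monodromy acts on the left. We use throughout
\[
\ell(u)=\log\sinh\tfrac u2,\qquad h(u)=u\,\ell'(u),\qquad s(u)=\tfrac2u\sinh\tfrac u2,
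\]
so that $\wp=-\ell''$. The functions $h$ and $\log s$ are even and holomorphic for $|\Im u|<2\pi$, and their derivatives are bounded for $|\Im u|\le3$. Positive constants $C,c_1,c_2$ and the meaning of ``small $R$'' depend only on $b$, $N$ and a compact set of parameters.

\subsection{Outline of the paper}
Section~\ref{secw} describes the effect of adding a box and proves the a priori bound. Section~\ref{seclim} derives the renormalization group equation and proves Theorem A. Section~\ref{secsd} treats $b=1$ and proves Theorem B. The Appendix identifies the minors of Section~\ref{secsd} with the weights \eqref{weight}.

\subsection{Perspectives}
\begin{enumerate}
\item We do not cover $\epsilon_1/\epsilon_2>0$, the range of unitary Toda theory for which the structure constants of \cite{MP} were proposed. The renormalization group equation is algebraic and insensitive to this sign. The a priori bound is not.
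\item The array $\sigma$ has the number of free entries expected for a basis of three-point blocks. We do not prove that the blocks of Theorem A span the space of all blocks.
\item The limit $R\to0$ is part of our formulas. A closed expression for $\mathcal Z$ without it is not known for $N\ge3$.
\end{enumerate}

\section{Instanton weights}\label{secw}
\subsection{Adding a box}
A \emph{character} is a finite sum $X=\sum n_xe^x$ of formal exponentials with integer coefficients. Its rank is $\sum n_x$. Put $\bar X=\sum n_xe^{-x}$ and $\E[X]=\prod[x]^{n_x}$, so that $\E[\bar X]=(-1)^{\operatorname{rk}X}\E[X]$. Define
\[
\mathsf A_k=\sum_ie^{\sigma_{k,i}},\qquad \mathsf B_k=\sum_{\text{level }k}e^\phi,\qquad
\mathsf S=(e^{b/2}-e^{-b/2})(e^{1/2b}-e^{-1/2b}),
\]
with $\mathsf A_0=\mathsf B_0=\mathsf B_N=0$. We use the standard character formula \cite{NY,CO}: the sum of $e^x$ over all factors $[x]$ of $\prod_{i,j}\mathsf N_{\lambda_{k,i}\lambda_{l,j}}(\sigma_{k,i}-\sigma_{l,j}-Q/2)$ equals
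\[
H_{kl}=\mathsf B_k\bar{\mathsf A}_l+\mathsf A_k\bar{\mathsf B}_l+\mathsf S\,\mathsf B_k\bar{\mathsf B}_l .
\]
Therefore
\begin{equation}\label{char}
w_R=\E[H]\prod_k(-\mathfrak q_k)^{n_k},\qquad H=\sum_{k=1}^{N-1}\bigl(H_{k,k+1}-e^{Q/2}H_{kk}\bigr),\qquad \operatorname{rk}H=0 .
\end{equation}
Set $Y_k(x)=\E[e^x(\bar{\mathsf A}_k+\mathsf S\bar{\mathsf B}_k)]$. Telescoping along the rows gives
\[
Y_k(x)=\frac{\prod_{\text{addable}}[x-\phi+Q/2]}{\prod_{\text{removable}}[x-\phi-Q/2]}\quad(0<k<N),\qquad Y_0=1,\qquad Y_N(x)=\prod_i[x-\theta_{1,i}],
\]
where the products run over the boxes that can be added or removed at level $k$. For one diagram the zeros and poles strictly interlace on a horizontal line. By \eqref{adm} they are therefore all simple.

\begin{lemma}\label{addbox}
Let $\bl^+$ arise from $\bl$ by adding a box of content $\phi$ at level $k$, and let $Y_k^+$ refer to $\bl^+$. For generic $\sigma$,
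\begin{equation}\label{qq}
w_R(\bl^+)\res_{x=\phi}Y_k^+(x+Q/2)+\mathfrak q_k\,w_R(\bl)\res_{x=\phi}\frac{Y_{k-1}(x)Y_{k+1}(x)}{Y_k(x-Q/2)}=0 .
\end{equation}
\end{lemma}
\begin{proof}
The changes of $H_{k,k+1}$ and $H_{k-1,k}$ multiply $w_R$ by $Y_{k+1}(\phi)$ and $(-1)^{k-1}Y_{k-1}(\phi)$. Write
\[
Y_k^+(x+Q/2)=\E[e^{x-\phi}(X_1-1)],\qquad Y_k(x-Q/2)=\E[e^{x-\phi}(X_2+1)] .
\]
The characters $X_1,X_2$ do not contain $e^0$, and $\operatorname{rk}X_2=k-1$. The change of $e^{Q/2}H_{kk}$ is $X_1+\bar X_2$. Hence
\[
\frac{w_R(\bl^+)}{w_R(\bl)}=-\mathfrak q_k\frac{Y_{k-1}(\phi)Y_{k+1}(\phi)}{\E[X_1]\,\E[X_2]} .
\]
This is \eqref{qq}, since $\E[X_1]$ is the residue of $Y_k^+(x+Q/2)$ and $\E[X_2]$ is the derivative of $Y_k(x-Q/2)$ at $x=\phi$.
\end{proof}

Introduce
\begin{equation}\label{Lambda}
\Lambda_k(u)=e^{R\gamma_k}\frac{Y_k\bigl(x-(k-1)Q/2\bigr)}{[x]\;Y_{k-1}(x-kQ/2)},\qquad u=Rx,\qquad k=1,\dots,N .
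\end{equation}
These are rational functions of $z=e^u$, equal to $e^{-R\theta_{0,k}}$ at $z=0$ and to $e^{R\theta_{\infty,k}}$ at $z=\infty$. Lemma~\ref{addbox} says that
\begin{equation}\label{pair}
\text{the residues of }\ w_R(\bl^+)\Lambda_k^+\ \text{ and }\ w_R(\bl)\Lambda_{k+1}\ \text{ at }\ u=R(\phi+kQ/2)\ \text{ cancel.}
\end{equation}
For generic $\sigma$, every pole of every $\Lambda_k$ other than $u=0$ occurs in exactly one such pair. Identities between finite sums deduced from \eqref{pair} extend to all admissible $\sigma$ by continuity.

\subsection{A priori bound}
\begin{prop}\label{apriori}
There is $\delta_0=\delta_0(b,N)>0$ such that, under \eqref{adm} and for small $R$,
\[
\sum_\bl|w_R(\bl)|\,e^{\delta_0R|\bl|/2}\le\exp\Bigl(C\log^3\frac1R\Bigr).
\]
\end{prop}
\begin{proof}
Put $n=|\bl|\ge1$ and $\mathsf L=\log(n+1)$. Let $\varrho$ be the side of the largest square contained in one of the diagrams.

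\smallskip\noindent\underline{\it Step 1}. We smooth the logarithm. Let $\hat\psi$ be smooth and even, with $0\le\hat\psi\le1$, equal to $1$ on $[-\xi_0,\xi_0]$ and supported in $[-2\xi_0,2\xi_0]$. The number $\xi_0\le(b+b^{-1})^{-1}$ is fixed below. On the real line let $f=\psi*\log|[\,\cdot\,]|$.

The first two derivatives of $\log|[x]|$ are bounded in modulus by $\frac R2+\frac1{|x|}$ and $x^{-2}$. Since $\psi$ is an even Schwartz function of integral $1$, we get, uniformly in $R\le1$,
\[
|f'(x)|\le\frac R2+\frac C{1+|x|},\qquad |f''(x)|\le\frac C{1+|x|},\qquad \bigl|f(x)-\log|[x]|\bigr|\le\frac C{|x|}\quad(|x|\ge1).
\]
For complex $x$ we have $|[x]|^2=[\Re x]^2+4R^{-2}\sin^2(R\,\Im x/2)$. Thus, for bounded $\Im x$,
\[
\log|[x]|\le f(\Re x)+C/(1+|x|).
\]
The opposite inequality, with $-C$, holds if $x$ is also bounded away from $0$. By \eqref{adm} this is the case for all factors in the denominator of \eqref{weight}.

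Along a row or a column, the real parts of the arguments in $\mathsf N_{\lambda\lambda'}$ are monotone, with steps at least $\min(b,b^{-1})$. The same holds for the contents. Each diagram is covered by $\varrho$ rows and $\varrho$ columns. So the sum of $1/(1+|x|)$ over all factors, or over all contents, is at most $C\varrho\mathsf L$. Writing $f\{\sum n_xe^x\}=\sum n_xf(\Re x)$, we conclude that
\[
\log|w_R|\le-R\sum_kn_k\Re(\gamma_k-\gamma_{k+1})+f\{H\}+C\varrho\mathsf L .
\]

\noindent\underline{\it Step 2}. In the part of $f\{H\}$ linear in the $\mathsf B_k$, a box at level $k$ contributes, by Taylor's formula,
\[
\Re(d_k-d_{k+1})f'(\Re\phi)+O\bigl(1/(1+|\phi|)\bigr).
\]
This part is therefore at most $\frac R2\sum_kn_k|\Re(d_k-d_{k+1})|+C\varrho\mathsf L$.

For the quadratic part, put $\beta_k(\xi)=\sum_{\text{level }k}e^{i\xi\Re\phi}$. The distribution $(\log|[x]|)''$ has Fourier transform $\pi\xi\coth(\pi\xi/R)\ge\max(\pi|\xi|,R)$. The quadratic part equals
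\[
-\frac1{2\pi}\int\frac{4\sin\frac{b\xi}2\sin\frac\xi{2b}}{\xi^2}\,\hat\psi(\xi)\,\pi\xi\coth\frac{\pi\xi}R\,
\Bigl(\cos\frac{Q\xi}2\sum_k|\beta_k|^2-\sum_k\Re\,\beta_k\bar\beta_{k+1}\Bigr)d\xi .
\]
Positivity of the Cartan matrix gives $\sum\Re\,\beta_k\bar\beta_{k+1}\le\cos\frac\pi N\sum|\beta_k|^2$. If $\xi_0=\xi_0(b,N)$ is small, the integrand is nonnegative, and the quadratic part is at most $-c_1\mathsf E$, where $c_1=c_1(b,N)$ and
\[
\mathsf E=\sum_k\int_{|\xi|\le\xi_0}(|\xi|+R)\,|\beta_k(\xi)|^2d\xi .
\]

\noindent\underline{\it Step 3}. The Fej\'er kernel $\mathsf F(x)=\int(1-|\xi|/\xi_0)_+e^{i\xi x}d\xi$ is nonnegative, and $\mathsf F(0)=\xi_0$. Hence
\[
\int_{|\xi|\le\xi_0}|\beta_k|^2d\xi\ge\sum_{\phi,\phi'}\mathsf F(\Re\phi-\Re\phi')\ge\xi_0n_k,\qquad\text{so that}\qquad \mathsf E\ge\xi_0Rn .
\]
A diagram $\lambda_{k,i}$ containing a $\varrho\times\varrho$ square has at least $\varrho$ boxes with $|\phi-\sigma_{k,i}|\le b+b^{-1}$. At these boxes $\mathsf F(\phi-\sigma_{k,i})\ge\xi_0/2$. Splitting the integral at $|\xi|=1/n$ and using Cauchy--Schwarz,
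\[
\tfrac12\xi_0\varrho\le\int_{|\xi|\le\xi_0}|\beta_k|\,d\xi\le2+(2\mathsf E\mathsf L)^{1/2}.
\]
Take $\delta_0=c_1\xi_0/4$, and use one half of $c_1\mathsf E$ for each of the two lower bounds. Since $\gamma-d/2=\theta_\infty$ and $\gamma+d/2=-\theta_0$, the conditions \eqref{adm} give
\[
\log|w_R(\bl)|\le-\delta_0Rn-c_2\varrho^2/\mathsf L+C\varrho\mathsf L .
\]
There are at most $(n+1)^{N^2\varrho}$ configurations with given $n$ and $\varrho$. Summing over $\varrho$ yields
\[
\sum_{|\bl|=n}|w_R(\bl)|\le\exp\bigl(-\delta_0Rn+C\mathsf L^3\bigr),
\]
and summing over $n$ proves the proposition.
\end{proof}

\section{The four-dimensional limit}\label{seclim}
\subsection{Observables}
Encode a configuration by the measures $\mu_k^\bl=R\sum_{\text{level }k}\delta_{R\phi}$, $k=1,\dots,N-1$. It is useful to let the measures and the radius vary independently.

For an integer $m\ge1$, let $\mathsf M_m$ be the set of tuples $\mu=(\mu_1,\dots,\mu_{N-1})$ of finitely supported complex measures in the strip $|\Im v|<1/m$. We set $\mu_0=\mu_N=0$ and
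\[
|\mu|_m=\max\Bigl\{m,\ \sum_k\|\mu_k\|,\ \max_{v\in\operatorname{supp}\mu}|v|\Bigr\},
\]
where $\|\cdot\|$ is the total variation. A function on $\mathsf M_m$ is \emph{holomorphic} if it is holomorphic in the masses and positions of any finite number of atoms. Define:
\begin{itemize}
\item $\mathcal A_m$, the set of holomorphic $F$ on $\mathsf M_m$ with $|F(\mu)|\le|\mu|_m^m$;
\item $\mathcal G_m$, the set of holomorphic $G(\mu,r)$ on $\mathsf M_m\times\{|r|\le m^{-5}\}$ with $|G(\mu,r)|\le|\mu|_m^m\exp\bigl(m^5|r|\,|\mu|_m\bigr)$.
\end{itemize}
Both sets increase with $m$ under restriction. Elements of $\bigcup_m\mathcal G_m$ are called \emph{tame families}. The polynomials in Theorem A(ii) belong to $\mathcal A_m$ for large $m$.

\beg{lemma}\label{taylor}
Let $G=\sum_jr^jG_j\in\mathcal G_m$. Then $G_0\in\mathcal A_m$, $e^{-1}G_j\in\mathcal A_{m+6j}$, and
\[
\Bigl|G-\sum_{j<p}r^jG_j\Bigr|\le7\,(2|r|)^p\,|\mu|_m^{m+6p}\exp\bigl(m^5|r|\,|\mu|_m\bigr).
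\]
\end{lemma}
\begin{proof}
Cauchy's inequality on $|r|=|\mu|_m^{-6}$ gives $|G_j|\le e|\mu|_m^{m+6j}$. If $2|r||\mu|_m^6\le1$, sum the tail of the series. Otherwise estimate $G$ and the partial sum separately.
\end{proof}

Put $m_R=\log^4\frac1R$. For small $R$ and $m\le R^{-1/2}$ we have $\mu^\bl\in\mathsf M_m$ and $|\mu^\bl|_m\le m+CR|\bl|$. By Proposition~\ref{apriori} and the inequality $x^p\le(p/\eta)^pe^{\eta x}$, there is $\eta>0$ such that
\begin{equation}\label{moments}
|R^{-\kappa}|\sum_\bl|w_R(\bl)|\,|\mu^\bl|_m^{\,p}\,e^{\eta|\mu^\bl|_m}\le e^{m_R}(Cp)^p\qquad\text{for all }p\ge m .
\end{equation}
We write $\la F\ra_R$ and $\la G\ra_R$ for the averages \eqref{average} of $F(\mu^\bl)$ and $G(\mu^\bl,R)$.

\subsection{Renormalization group equation}
\begin{prop}\label{RG}
There is $m_0$ with the following property. For every $m\ge m_0$ and $F\in\mathcal A_m$ there exists $G\in\mathcal G_{m+24}$ such that
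\[
\frac d{dR}\la F\ra_R=\la G\ra_R
\]
for all small $R$ with $m\le m_R$.
\end{prop}
\begin{proof}
Let $\mu\in\mathsf M_{m+24}$ and $|r|\le m^{-5}$, and abbreviate $|\mu|=|\mu|_{m+24}$. Denote by $\mathsf S_r$ the difference operator obtained from $\mathsf S$ by reading $e^x$ as the shift by $rx$. Thus $\mathsf S_r=r^2\partial^2+O(r^4)$. Put $\nu_k=\mu_k-\mu_{k-1}$, and let $F_l(u)$ be the derivative of $F$ at $\mu$ in the direction of the unit atom $\delta_u^{(l)}$ at level $l$.

\smallskip\noindent\underline{\it Step 1: the derivative}. We have $R\partial_R\log[x]=h(Rx)-1$. By \eqref{char}, $R\partial_R\log w_R=U(\mu^\bl,R)$, where
\begin{align*}
U(\mu,r)=\sum_{k=1}^{N-1}\biggl\{&\int\Bigl(\gamma_{k+1}-\gamma_k+\frac1r\sum_{\pm,j}h(v-r\sigma_{k\pm1,j})-\frac1r\sum_{\pm,j}h\bigl(v-r\sigma_{k,j}\pm\tfrac{rQ}2\bigr)\Bigr)d\mu_k(v)\\
&+\frac1{r^2}\iint\mathsf S_rh(v-v')\,d\mu_k\,d\mu_{k+1}-\frac1{r^2}\iint\mathsf S_rh\bigl(v-v'+\tfrac{rQ}2\bigr)d\mu_k\,d\mu_k\biggr\}.
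\end{align*}
This function is holomorphic in $r$ and bounded by $C|\mu|^2$. Its value at $r=0$ is
\begin{equation}\label{U0}
U(\mu,0)=\sum_{k=1}^N\Bigl\{\int\bigl(d_kh'(v)-\gamma_k\bigr)d\nu_k-\frac12\iint h''(v-v')\,d\nu_k\,d\nu_k\Bigr\}.
\end{equation}
Let $\mu^t$ be obtained from $\mu$ by multiplying all masses and positions by $t$. Then $R\partial_R(w_RF)=w_R\,\mathcal D_RF$, with
\[
\mathcal D_rF=U(\mu,r)F+\partial_tF(\mu^t)\big|_{t=1}=U(\mu,r)F+\sum_l\int\bigl(vF_l(v)\bigr)'d\mu_l(v).
\]
Cauchy's inequality on $|t-1|=|\mu|^{-4}$ gives $|\mathcal D_rF|\le C|\mu|^{m+4}$.

\smallskip\noindent\underline{\it Step 2: the Ward identity}. Extend \eqref{Lambda} to arbitrary $(\mu,r)$ by writing
\[
Y_k(u/r)=\prod_i\frac2r\sinh\frac{u-r\sigma_{k,i}}2\cdot\exp\Bigl(\frac1r\int\mathsf S_r\ell(u-v)\,d\mu_k(v)\Bigr).
\]
Define
\[
\mathcal L_rF(\mu)=\frac1{r^2}\sum_{k=1}^N\oint\frac{du}{2\pi i}\;u\,\Lambda_k(u)\,F\Bigl(\mu+r\sum_{l<k}\delta^{(l)}_{u-lrQ/2}\Bigr).
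\]
The contour is the boundary of the rectangle $|\Re u|\le|\mu|+1$, $|\Im u|\le(m+\frac12)^{-1}$. For large $m$ it encloses the singularities of $\Lambda_k$ and stays at distance at least $m^{-2}$ from them, and the argument of $F$ lies in $\mathsf M_m$. On the contour $|\log\Lambda_k|\le C|r|m^4|\mu|$ and $|F|\le(|\mu|+3)^m\le e^3|\mu|^m$. So $r^2\mathcal L_rF$ is holomorphic, and each of its $N$ terms is bounded by $C|\mu|^{m+2}\exp(m^5|r||\mu|)$.

We claim that
\begin{equation}\label{LF}
\la\mathcal L_RF\ra_R=0 .
\end{equation}
The factor $u$ removes the pole at $u=0$. The other residues cancel in the pairs \eqref{pair}, because $F$ has the same argument in both members of a pair. The pairing preserves $|\bl|+k$. The finitely many terms with a given value of $|\bl|+k$ thus sum to zero, and \eqref{moments} allows us to group the series in this way.

\smallskip\noindent\underline{\it Step 3: the leading order}. Put
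\[
y_k(u)=-(d_1+\dots+d_k)\,\ell'(u)+\int\ell''(u-v)\,d\mu_k(v),
\]
so that $y_0=y_N=0$ and $J_k=-\gamma_k-y_k+y_{k-1}$. Taylor expansion gives $\log\Lambda_k=-rJ_k+r^2J_k^{(1)}+O(r^3)$, where
\[
J_k^{(1)}=\frac Q2\bigl(ky_{k-1}'-(k-1)y_k'\bigr)+\frac12\Bigl(\sum_i\sigma_{k,i}^2-\sum_i\sigma_{k-1,i}^2-\frac{Q^2k(k-1)}4\Bigr)\ell'' .
\]
Since $\sum J_k=0$ and $\sum k(k-1)=4(\rho,\rho)$,
\[
\sum_k\Lambda_k=N+r^2\Bigl(\frac12(J,J)+Q\sum_ky_k'+\Delta(\theta_1)\,\ell''\Bigr)+O(r^3).
\]
Terms holomorphic inside the contour do not contribute. Therefore $\mathcal L_rF$ is regular at $r=0$, and
\[
\mathcal L_0F=\oint\frac{du}{2\pi i}\,u\Bigl\{\Bigl(\frac12(J,J)+Q\sum_ky_k'+\Delta(\theta_1)\,\ell''\Bigr)F-\sum_ly_lF_l\Bigr\}.
\]
The last term gives $\sum_l\int(vF_l)'d\mu_l$. For the others, apply $\oint\frac{du}{2\pi i}\,u\,(\cdot)$ as follows:
\begin{gather*}
\ell''(u-v)\mapsto-1,\qquad \ell'(u)^2\mapsto1,\qquad \sum_ky_k'\mapsto(\rho,d),\\
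\ell'(u)\,\ell''(u-v)\mapsto-h'(v),\qquad \ell''(u-v)\,\ell''(u-v')\mapsto-h''(v-v').
\end{gather*}
By \eqref{U0}, the coefficient of $F$ is $U(\mu,0)+\frac12(d,d)+Q(\rho,d)-\Delta(\theta_1)$. In other words,
\begin{equation}\label{key}
\mathcal L_0=\mathcal D_0-\kappa .
\end{equation}

\noindent\underline{\it Step 4}. Set $G=r^{-1}(\mathcal D_r-\kappa-\mathcal L_r)F$. By \eqref{key} it is holomorphic at $r=0$. Termwise differentiation is justified by \eqref{moments}, and together with \eqref{LF} it gives $\frac d{dR}\la F\ra_R=\la G\ra_R$.

For large $m$, Steps 1 and 2 show that $|r^3G|\le|\mu|^{m+5}\exp(m^5|r||\mu|)$. Divide by $|r|^3$ when $|r|\ge|\mu|^{-6}$, and use the maximum principle otherwise. This gives $G\in\mathcal G_{m+24}$.
\end{proof}

\subsection{Existence of the limit}
\begin{prop}\label{limit}
For every tame family $G$, the limit of $\la G\ra_R$ as $R\to0$ exists locally uniformly in the parameters, and depends only on $G(\cdot,0)$.
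\end{prop}
\begin{proof}
Let $\mathsf K_m(R)=m^{-2m}\sup_{F\in\mathcal A_m}|\la F\ra_R|$. Fix a small $R_0$. For $R\le R_0$ define
\[
\mathsf K(R)=\max\Bigl\{1,\ \sup\bigl\{\mathsf K_m(R'):R\le R'\le R_0,\ m_0\le m\le m_{R'}\bigr\}\Bigr\}.
\]
This function is monotone, and finite by \eqref{moments}. The same estimate shows that observables of high degree are harmless:
\begin{equation}\label{high}
\mathsf K_m(R)\le1\qquad\text{for }m_R\le m\le R^{-1/2}.
\end{equation}
Hence $\mathsf K_m(R)\le\mathsf K(R)$ in the whole range $m_0\le m\le R^{-1/2}$.

Let $G\in\mathcal G_m$ with $m_0\le m\le2m_R$. Apply Lemma~\ref{taylor} with $p=\lceil m_R\rceil$, so that $m+6p\le9m_R$, and bound the remainder by \eqref{moments}:
\[
|\la G-G_0\ra_R|\le e\,\mathsf K(R)\sum_{1\le j<p}R^j(m+6j)^{2(m+6j)}+7(2R)^{m_R}e^{m_R}(Cm_R)^{9m_R}.
\]
We have $(m+6j)^{2(m+6j)}\le m^{2m}(9e\,m_R)^{12j}$. As $m_R$ grows more slowly than any power of $1/R$, it follows for small $R_0$ that
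\begin{equation}\label{GG0}
|\la G-G_0\ra_R|\le R^{1/2}m^{2m}\mathsf K(R),\qquad |\la G\ra_R|\le2m^{2m}\mathsf K(R).
\end{equation}
Proposition~\ref{RG} now gives, for $F\in\mathcal A_m$ and $m_0\le m\le m_R$,
\begin{equation}\label{der}
\Bigl|\frac d{dR}\la F\ra_R\Bigr|\le2(m+24)^{2(m+24)}\mathsf K(R)\le C\,m_R^{48}\,m^{2m}\mathsf K(R).
\end{equation}
Integrate from $R$ to the largest $R_1\le R_0$ with $m_{R_1}\ge m$. Either $R_1=R_0$, or \eqref{high} applies at $R_1$. In both cases $\mathsf K_m(R_1)\le\mathsf K(R_0)$. Therefore
\[
\mathsf K(R)\le\mathsf K(R_0)+C\int_R^{R_0}m_{R'}^{48}\,\mathsf K(R')\,dR' .
\]
The function $m_R^{48}$ is integrable at $0$, so $\mathsf K$ is bounded by Gr\"onwall's lemma. By \eqref{der}, every $\la F\ra_R$ then has a limit. By \eqref{GG0}, $\la G\ra_R$ and $\la G_0\ra_R$ have the same limit.
\end{proof}

This proves Theorem A(i) and (ii), except for the nonvanishing. Take $\theta_1$ with distinct imaginary parts, $\gamma$ deep in the dominant chamber, and $\sigma_{k,i}=\theta_{1,i}-(N-k)Q/2$. Then $d+Q\rho=\theta_1$, so $\kappa=0$. Since $\mathsf N_{\lambda\emptyset}(-Q)=0$ for $\lambda\ne\emptyset$, descending induction on the level shows that only the empty configuration contributes. Hence $\mathcal Z=1$ at this point.

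For rational $b^2$ the admissible domain is connected. For irrational $b^2$ its components are the convex sets on which the imaginary parts in each row $k<N$ have a given order. They are interchanged by permutations within the rows, which preserve $\mathcal Z$.

\subsection{Ward identities}
The generators of the $W_N$ algebra are given by the Miura transformation \cite{FL}. On the cylinder it reads
\[
\sum_{j=0}^NW_j[J]\,y^{N-j}=(y+Q\partial_u-J_1)\cdots(y+Q\partial_u-J_N)\cdot1 .
\]
The products are normally ordered with respect to the contraction $J_k(u)J_l(u')\sim(\delta_{kl}-\frac1N)\wp(u-u')$. The central charge is the one stated in Theorem A. The eigenvalues on the highest weight vector of weight $\theta$ are $\varpi_j(\theta)=u^jW_j[(\theta-Q\rho)/u]$. Acting on powers of $u$, one finds that they are determined by
\begin{equation}\label{hw}
\sum_{j=0}^N\varpi_j(\theta)\prod_{i=j}^{N-1}(x+iQ)=\prod_{k=1}^N\Bigl(x+\frac{N-1}2Q-\theta_k\Bigr).
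\end{equation}

Take finitely many points $u_a$ off the real axis of the cylinder, integers $p_a\ge0$ and formal variables $t_a\in\mathfrak h$. Put
\[
E=\exp\sum_a\bigl(t_a,\partial^{p_a}J(u_a)\bigr),\qquad f(u)=\sum_at_a\,\partial_{u_a}^{p_a}\wp(u-u_a).
\]
By Wick's theorem, the correlator of $W_j(u)$ with ${:}E{:}$ is $\mathcal W_j(u)=\la W_j[J+f](u)\,E\ra$. Theorem A(iii) asserts, coefficientwise in the $t_a$, that
\begin{equation}\label{ward}
\begin{gathered}
\mathcal W_j\text{ is a rational function of }z=e^u\text{ with poles only at }1\text{ and the }e^{u_a},\\
\mathcal W_j(-\infty)=e_j(-\theta_0)\la E\ra,\qquad \mathcal W_j(+\infty)=e_j(\theta_\infty)\la E\ra,\qquad
\lim_{u\to0}u^j\mathcal W_j(u)=\varpi_j(\theta_1)\la E\ra .
\end{gathered}
\end{equation}
Here $e_j$ is the elementary symmetric polynomial. In particular, all correlators of $W_N$ currents are rational and obey the operator product expansions. At $0,1,\infty$ they behave as near highest weight vectors. This is the definition of a three-point block.

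\begin{proof}[Proof of \eqref{ward}]
Adding a box at level $k$ multiplies $E$ by $\exp R(f_k-f_{k+1})(R\phi)$. Define $\tilde f_1=f_1$ and
\[
\tilde f_{k+1}(u)-\tilde f_k(u)=(f_{k+1}-f_k)(u-kRQ/2).
\]
Then \eqref{pair} holds with $w_RE$ and $\tilde\Lambda_k=e^{-R\tilde f_k}\Lambda_k$ in place of $w_R$ and $\Lambda_k$. Define $W_j^R$ by
\begin{equation}\label{qmiura}
\sum_jW_j^Ry^{N-j}=\prod_{k=1}^N\Bigl(y+\frac{\tilde\Lambda_ke^{RQ\partial_u}-1}R\Bigr)\cdot1=R^{-N}\sum_j(Ry-1)^{N-j}\chi_j,
\end{equation}
where the factors are ordered from left to right and
\[
\chi_j=\sum_{k_1<\dots<k_j}\prod_{i=1}^j\tilde\Lambda_{k_i}\bigl(u+(i-1)RQ\bigr).
\]
For fixed $u\ne u_a$ off the real axis, the coefficients of $EW_j^R$ are tame families. Their values at $R=0$ are those of $EW_j[J+f]$. By Proposition~\ref{limit}, $\la EW_j^R\ra_R\to\mathcal W_j(u)$.

If a term of $\chi_j$ contains both $\tilde\Lambda_k$ and $\tilde\Lambda_{k+1}$, then $Y_k$ cancels from it. The terms that contain exactly one of them are paired by $k\leftrightarrow k+1$, and the poles due to $Y_k$ cancel by \eqref{pair}. Group the series for $\la E\chi_j\ra_R$ by the value of $|\bl|+\sum k_i$. Each group is rational in $z$ and finite at $0$ and $\infty$. Its denominator divides $\prod_{i=0}^{j-1}(ze^{iRQ}-1)$ times a fixed polynomial whose roots lie within $O(R)$ of the $e^{u_a}$. Such functions form a finite-dimensional space, so the sum has the same form and can be evaluated termwise at $z=0,\infty$.

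The same is true of $\la EW_j^R\ra_R$, since $W_j^R$ is a combination of $\chi_0,\dots,\chi_j$. The denominators converge as $R\to0$, and hence so do the numerators. This proves the first line of \eqref{ward}. The values at $u=\pm\infty$ follow from those of $\Lambda_k$.

Finally, the functions $p_j^R(u)=\la EW_j^R\ra_R\prod_{i=0}^{j-1}(u+iRQ)$ converge to $u^j\mathcal W_j(u)$ uniformly near $u=0$. Setting $y=1/R$ in \eqref{qmiura} gives $\sum_jR^jW_j^R=\chi_N$, and all $Y_k$ with $k<N$ cancel from $\chi_N$. Thus, for fixed $x$,
\[
\sum_jp_j^R(Rx)\prod_{i=j}^{N-1}(x+iQ)=\la E\ra_R\,\chi_N(Rx)\prod_{i=0}^{N-1}(x+iQ)\longrightarrow\la E\ra\prod_k\Bigl(x+\frac{N-1}2Q-\theta_{1,k}\Bigr).
\]
Comparison with \eqref{hw} gives the last identity in \eqref{ward}. Theorem A is proved.
\end{proof}

\section{The self-dual case}\label{secsd}
From now on $b=1$, and \eqref{gen} holds.

\subsection{Monodromy coordinates}\label{secmon}
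We look for a system \eqref{fuchs} with $A_0\sim\Theta_0$, $A_1\sim\Theta_1$ and $A_0+A_1=-\Theta_\infty$. Its fundamental matrix on $\C\setminus\R_{\ge0}$ should satisfy
\[
\Phi(z-i0)=M_0\Phi(z+i0)\quad(0<z<1),\qquad \Phi(z-i0)=M_\infty^{-1}\Phi(z+i0)\quad(z>1).
\]
We normalize it by $\Phi=C_\infty z^{-\Theta_\infty}(1+O(z^{-1}))$, with $C_\infty$ lower unitriangular. There is at most one solution.

The monodromy around $1$ is $X^{-1}$, where $X=M_\infty M_0$. Consider the Gauss decomposition
\begin{equation}\label{gauss}
\mathcal P(x):=\tfrac12\bigl(e^{i\pi x}X+e^{-i\pi x}\bigr)e^{i\pi d}=L(x)\,\diag\Bigl(\frac{\Pi_k(x)}{\Pi_{k-1}(x)}\Bigr)\,U(x),\qquad \Pi_k(x)=\prod_i\cos\pi(x-\sigma_{k,i}).
\end{equation}
The $\Pi_k$ are the leading principal minors of $\mathcal P$. The lower and upper unitriangular factors $L,U$ are $1$-periodic. As $\Im x\to\pm\infty$ they tend exponentially fast to $L_\pm,U_\pm$, where
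\begin{equation}\label{LU}
L_+=U_+=1,\qquad L_-=M_\infty e^{-2\pi i\Theta_\infty},\qquad U_-=e^{-i\pi d-2\pi i\Theta_0}M_0\,e^{i\pi d}.
\end{equation}
Define the \emph{twists} by $\zeta_{k,i}=-\res_{x=\sigma_{k,i}+1/2}L_{k+1,k}(x)$ for $i\le k<N$. Diagonal conjugation of the monodromy rescales each row of $\zeta$, and leaves the monomials $\zeta^\bn$, $\bn\in\mathfrak L$, unchanged.

\begin{lemma}\label{GZ}
(a) At a point of $\sigma_{k,i}+\Z'$, $k<N$, only row $k+1$ of $L^{-1}$ and row $k$ of $U$ are singular. With subscripts denoting rows,
\[
\res\,(L^{-1})_{k+1}=\zeta_{k,i}\,(L^{-1})_k,\qquad \res\,U_k=\tilde\zeta_{k,i}\,U_{k+1},\qquad
\zeta_{k,i}\tilde\zeta_{k,i}=\frac{\Pi_{k-1}\Pi_{k+1}}{(\Pi_k')^2}\Bigl(\sigma_{k,i}+\frac12\Bigr).
\]
(b) Every choice of nonzero twists comes from exactly one pair $(M_0,M_\infty)$. This pair depends holomorphically on all parameters.
\end{lemma}
\begin{proof}
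(a) Row $l$ of $L^{-1}$ has denominator $\Pi_{l-1}$, and row $l$ of $U$ has denominator $\Pi_l$. At a zero of $\Pi_k$, both $\res(L^{-1})_{k+1}$ and $(L^{-1})_k$ are supported in the first $k$ entries. Both annihilate the leading $k\times k$ block of $\mathcal P$, which has rank $k-1$. This gives the first relation. The other two follow by taking residues in row $k+1$ of $L^{-1}\mathcal P=\diag(\Pi_l/\Pi_{l-1})\,U$.

(b) Suppose that the leading block $X^{(k)}$ is known. Let $t_i$ be its eigenvalues and $\mathsf v_i,\mathsf v_i^*$ dual bases of eigenvectors. Border it by a row $\mathsf r$, a column $\mathsf c$ and a corner entry $\mathsf x$. By Cramer's rule $\zeta_{k,i}$ is a nonzero multiple of $\mathsf r\mathsf v_i$, so the twists determine $\mathsf r$. Then $\mathsf c$ and $\mathsf x$ are determined by
\[
\frac{\det(t-X^{(k+1)})}{\det(t-X^{(k)})}=t-\mathsf x-\sum_i\frac{(\mathsf r\mathsf v_i)(\mathsf v_i^*\mathsf c)}{t-t_i}.
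\]
Finally, the row sums of $\sigma$ ensure that $X$ factors uniquely as $M_\infty M_0$ with the prescribed diagonals.
\end{proof}

\subsection{Fredholm determinant}
A \emph{site} is a triple $\xi=(k,i,p)$ with $i\le k<N$ and $p\in\Z'$. It is a \emph{particle} if $p>0$ and a \emph{hole} if $p<0$. Put $x_\xi=\sigma_{k,i}+p$ and $v_\xi=Rx_\xi$. Let $(\alpha_\xi,\beta_\xi)$ be $(k+1,k)$ for a particle and $(k,k+1)$ for a hole, and let $\ba_\xi=\mathbf e_{\beta_\xi}-\mathbf e_{\alpha_\xi}\in\mathfrak h$. With $\Gamma_k^\pm(x)=\prod_i\Gamma\bigl(\frac12\pm(x-\sigma_{k,i})\bigr)$, define
\[
\omega_\xi^0=\zeta_{k,i}\frac{\Gamma^+_{k-1}\Gamma^+_{k+1}}{(\Gamma^+_k)^2}(x_\xi)\quad(p>0),\qquad
\omega_\xi^0=\tilde\zeta_{k,i}\frac{\Gamma^-_{k-1}\Gamma^-_{k+1}}{(\Gamma^-_k)^2}(x_\xi)\quad(p<0),
\]
and
\[
\omega_\xi=R\,\omega_\xi^0\,\bigl(R\,s(v_\xi)\bigr)^{(\ba_\xi,d)}e^{-(\ba_\xi,\gamma)v_\xi},\qquad
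K_{\xi\xi'}=\omega_\xi\,\delta_{\beta_\xi\alpha_{\xi'}}\,\mathsf k(v_\xi-v_{\xi'}),\qquad \mathsf k(u)=\frac1{e^u-1}.
\]
By Stirling's formula and \eqref{gen}, $\omega_\xi$ decays exponentially in $|v_\xi|$. For fixed small $R$ the values of $\mathsf k$ occurring in $K$ are bounded. So classical Fredholm theory applies, and the series below converge absolutely by Hadamard's inequality.

The principal minor of $-K$ on a finite set $S$ of sites vanishes unless $S$ is \emph{balanced}, that is, has as many particles as holes at each level. For balanced $S$ it is, up to sign, a product of $N$ Cauchy determinants. Ordering the sites by level, we obtain
\begin{equation}\label{tauR}
\tau_R:=\det(1-K)=\sum_{S\text{ balanced}}\mathsf m_R(S),\qquad
\mathsf m_R(S)=\prod_{\xi\in S}\omega_\xi\prod_{\xi<\xi'}\Bigl(2\sinh\frac{v_\xi-v_{\xi'}}2\Bigr)^{(\ba_\xi,\ba_{\xi'})}.
\end{equation}
The sign is checked by induction on $|S|$, regarding the positions as free variables and letting a particle and a hole of one level collide. Define also
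\begin{equation}\label{PsiR}
\Psi_R(u)_{\alpha\beta}=\frac1{\tau_R}\sum_S\det\begin{pmatrix}\delta_{\alpha\beta}&-\delta_{\alpha\alpha_{\xi'}}\mathsf k(u-v_{\xi'})\\[1mm] \omega_\xi\,\delta_{\beta_\xi\beta}&-K_{\xi\xi'}\end{pmatrix}_{\xi,\xi'\in S},
\end{equation}
where $S$ runs over all finite sets of sites. Each nonzero term is again a Cauchy product, with two additional points $u$ and $+\infty$.

For $\bn\in\mathfrak L$, let $S_\bn$ consist of the sites $(k,i,p)$ with $p$ between $0$ and $n_{k,i}$. The constants in \eqref{kyiv} are defined by
\begin{equation}\label{Nn}
\zeta^\bn\mathcal N_\bn(\sigma)=\mathsf m_0(S_\bn),\qquad \mathsf m_0(S)=\prod_{\xi\in S}\omega^0_\xi\prod_{\xi<\xi'}(x_\xi-x_{\xi'})^{(\ba_\xi,\ba_{\xi'})}.
\end{equation}

By \emph{far circles} we mean a sequence of circles $\Re u=\pm T$, $T\to\infty$, that keep a fixed distance from the points $v_\xi$. Consider the following discrete Riemann--Hilbert problem for a meromorphic matrix function $\hat\Psi$ on the cylinder:
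\begin{itemize}
\item $\hat\Psi$ has poles only at the $v_\xi$, and $\bigl(1-\frac{\omega_\xi}{u-v_\xi}E_{\alpha_\xi\beta_\xi}\bigr)\hat\Psi$ is holomorphic at $v_\xi$, where $E_{\alpha\beta}$ is a matrix unit;
\item $\hat\Psi$ is bounded on the far circles, and tends to $1$ on them as $\Re u\to+\infty$.
\end{itemize}

\begin{lemma}\label{dRH}
This problem is solvable if and only if $\tau_R\ne0$. Its unique solution is then $\Psi_R$, and $\det\Psi_R=1$. Moreover,
\begin{equation}\label{wick}
\bigl(\Psi_R(u)\Psi_R(u')^{-1}\bigr)_{kk}=\frac1{\tau_R}\sum_S\mathsf m_R(S)\frac{\psi_k(u)}{\psi_k(u')},\qquad
\psi_k(u)=\prod_{\xi\in S}\Bigl(\sinh\frac{u-v_\xi}2\Bigr)^{(\ba_\xi,\mathbf e_k)}.
\end{equation}
\end{lemma}
\begin{proof}
By Liouville's theorem a solution has determinant $1$ and is unique. Look for its rows in the form $\hat\Psi_\alpha=\mathbf e_\alpha+\sum_{\alpha_\xi=\alpha}\mathsf k(u-v_\xi)\,\varrho_\xi$. The residue conditions become $((1-K)\varrho)_\xi=\omega_\xi\mathbf e_{\beta_\xi}$. If $\tau_R\ne0$, Fredholm's formula gives \eqref{PsiR}.

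If $\tau_R=0$, the homogeneous equation produces a nonzero column $\varphi(u)$ that satisfies the residue conditions and vanishes at $+\infty$. For any solution $\hat\Psi$, Liouville's theorem would force $\hat\Psi^{-1}\varphi=0$. So there is no solution.

To prove \eqref{wick}, multiply the corner entry in \eqref{PsiR} by $\mathsf k(u-u')$ and the rest of the first column by $\mathsf k(v_\xi-u')$. The resulting function of $u$ satisfies the same residue conditions, has an extra pole at $u'$ with residue $1$, and vanishes at $+\infty$. By Liouville's theorem it equals $\Psi_R(u)\Psi_R(u')^{-1}\mathsf k(u-u')$. Cauchy's formula evaluates the terms of its diagonal entries as $\mathsf m_R(S)\,\mathsf k(u-u')\psi_k(u)/\psi_k(u')$.
\end{proof}

\subsection{Asymptotics of the discrete problem}
Let $g(u)=e^{-\gamma u}s(u)^d$. If $\Phi$ exists, put $\Psi=(g\,u^d)^{-1}\Phi$ for $0<\Im u<2\pi$. The connection matrices of $\Phi$ at $0$ and $\infty$ are triangular, like $M_0$ and $M_\infty$. So the inequalities in \eqref{gen} imply that $\Psi(+\infty)=1$, and that $\Psi(-\infty)$ exists and is invertible, with $A_0=\Psi(-\infty)^{-1}\Theta_0\Psi(-\infty)$.

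\begin{prop}\label{asym}
Suppose that $\Phi$ exists. Then $\tau_R\ne0$ for small $R$. For any fixed $\delta\in(0,\frac12)$, in the region $2\delta\le\Im u\le2\pi-2\delta$ we have
\[
\Psi_R=\Psi\,\mathcal R,\qquad \mathcal R=1+O(R),\qquad \int_\R\|\mathcal R'(t+i\pi)\|\,dt=O(R).
\]
The estimates are uniform in $u$ and locally uniform in the parameters.
\end{prop}
\begin{proof}
\underline{\it Step 1}. In the upper half plane $\Phi=C_+u^{\Theta_1}V(u)$, where $X=C_+e^{-2\pi i\Theta_1}C_+^{-1}$ and $V$ is holomorphic and invertible for $|\Im u|<2\pi$. Put $C_-=e^{-i\pi d}C_+e^{i\pi\Theta_1}$, so that
\begin{equation}\label{Pdiag}
\mathcal P(x)=C_+\cos\pi(x-\Theta_1)\,C_-^{-1}.
\end{equation}
View $\Psi$ as a function on the cylinder cut along $\R$. The jumps of $\Phi$ and \eqref{LU} give, for $0<\pm\Im u<\pi$ and with principal branches,
\begin{equation}\label{outer}
\Psi=(g\,u^d)^{-1}L_\pm^{-1}C_+u^{\Theta_1}V=\bigl(g\,(-u)^d\bigr)^{-1}U_\pm C_-(-u)^{\Theta_1}V .
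\end{equation}

\noindent\underline{\it Step 2}. Near $u=0$ the problem can be solved in gamma functions. Introduce the diagonal matrices
\[
D^+_k=\frac{\Gamma(\frac12+x)\Gamma^+_{k-1}}{\Gamma^+_k},\quad D^-_k=\frac{\Gamma^-_k}{\Gamma(\frac12-x)\Gamma^-_{k-1}},\quad
G^+=\frac{\Gamma(\frac12+x)}{\Gamma(\frac12+x-\Theta_1)},\quad G^-=\frac{\Gamma(\frac12-x+\Theta_1)}{\Gamma(\frac12-x)}.
\]
For $\pm\Re x\ge0$, Stirling's formula gives $D^\pm=(\pm x)^d(1+O(x^{-1}))$ and $G^\pm=(\pm x)^{\Theta_1}(1+O(x^{-1}))$. By the reflection formula,
\[
\frac{D_k^+}{D_k^-}=\frac{\Pi_k}{\Pi_{k-1}\cos\pi x},\qquad \frac{G^+}{G^-}=\frac{\cos\pi(x-\Theta_1)}{\cos\pi x}.
\]
Comparing \eqref{gauss} with \eqref{Pdiag}, we see that the two expressions in
\[
\Psi^{\rm loc}(x):=(D^+)^{-1}L^{-1}C_+G^+=(D^-)^{-1}UC_-G^-
\]
agree. The factors $\Gamma(\frac12\pm x)$ cancel in them. The only poles allowed by both expressions are the points $x_\xi$. Apply Lemma~\ref{GZ}(a) to the first expression at the particles and to the second at the holes. It shows that $\Psi^{\rm loc}$ satisfies the residue conditions at $x_\xi$ with the constants $\omega_\xi^0$.

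\smallskip\noindent\underline{\it Step 3}. Write $x=u/R$. Cut the strip $|\Im u|<\delta$ into three parts by two vertical segments. Choose them within distance $R$ of $\Re u=\pm1$, in such a way that $x$ keeps a fixed distance from the poles of $L$ and $U$. Let $P=\Psi$ outside the strip, and inside it let
\[
P=\begin{cases}
(gR^d)^{-1}\Psi^{\rm loc}(x)\,R^{\Theta_1}V&\text{in the middle},\\
(gR^dD^+)^{-1}L(x)^{-1}(gR^dD^+)\cdot(g\,u^d)^{-1}C_+u^{\Theta_1}V&\text{on the right},\\
(gR^dD^-)^{-1}U(x)\,(gR^dD^-)\cdot\bigl(g\,(-u)^d\bigr)^{-1}C_-(-u)^{\Theta_1}V&\text{on the left}.
\end{cases}
\]
Then $P$ satisfies exactly the residue conditions at $v_\xi$ with the constants $\omega_\xi$.

In the last two lines, the factor after the dot is the continuation of $\Psi$ from above. It is bounded together with its inverse. The factor before the dot is unitriangular, and by \eqref{gen} its off-diagonal entries decay exponentially in $|u|$. Use \eqref{outer}, Stirling's formula, and the exponential convergence of $L,U$ to $L_\pm,U_\pm$. We find that on the two lines and the two segments all jumps are
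\[
P_+^{-1}P_-=1+O\bigl(Re^{-c_1|u|}\bigr).
\]

On this contour $\mathsf k(u-v)$ differs from the Cauchy kernel by a bounded function. The standard small norm argument \cite{DZ} therefore applies in $L^2$ with the weight $e^{-c_1|u|}$. It yields
\[
\mathcal R(u)=1+\int\mathsf k(u-v)\,\varrho(v)\,dv,\qquad \|\varrho\|_{L^1}=O(R),
\]
such that $P\mathcal R$ has no jumps. The jumps are analytic and the contour can be moved, so $\mathcal R$ is bounded on the far circles and tends to $1$ at $+\infty$. By Lemma~\ref{dRH}, $\tau_R\ne0$ and $\Psi_R=P\mathcal R$. The estimates follow from the integral formula, since $\mathsf k'$ decays exponentially in both directions.
\end{proof}

\subsection{Tau function}
\begin{proof}[Proof of Theorem B]
\underline{\it Step 1}. Suppose first that $\Phi$ exists. For balanced $S$ the powers of $R$ cancel in \eqref{tauR}, and
\begin{equation}\label{mR}
\log\frac{\mathsf m_R(S)}{\mathsf m_0(S)}=\sum_{\xi\in S}\bigl(\ba_\xi,\;d\log s(v_\xi)-\gamma v_\xi\bigr)+\frac12\sum_{\xi,\xi'\in S}(\ba_\xi,\ba_{\xi'})\log s(v_\xi-v_{\xi'}).
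\end{equation}
Since $\sum\ba_\xi=0$, applying $R\partial_R$ amounts to replacing $\log s$ by $h$. Put $J^\emptyset=-\gamma+d\,\ell'(u)$ and $J^S=J^\emptyset+\sum_\xi\ba_\xi\ell'(u-v_\xi)$. The residues of $u\,\ell'(u-v)\ell'(u-v')$ in the strip $|\Im u|<\pi$ add up to $h(v-v')$. Integrating over the boundary of this strip and using periodicity, we get
\[
R\partial_R\log\mathsf m_R(S)=\oint\frac{du}{2\pi i}\,\frac u2\bigl((J^S,J^S)-(J^\emptyset,J^\emptyset)\bigr)=-\frac12\int_{\R+i\pi}\bigl((J^S,J^S)-(J^\emptyset,J^\emptyset)\bigr)du .
\]

We average this with the weights $\mathsf m_R(S)/\tau_R$. Differentiate \eqref{wick} once and twice at $u=u'$. The average of $\psi_k'/\psi_k$ is $(\Psi_R'\Psi_R^{-1})_{kk}$. Because $\prod\psi_k=\det\Psi_R=1$, the average of $\sum_k(\psi_k'/\psi_k)^2$ is $\Tr(\Psi_R'\Psi_R^{-1})^2$. So the average of $(J^S,J^S)$ is $\Tr(\Phi_R^{-1}\partial_u\Phi_R)^2$, where $\Phi_R=g\,u^d\Psi_R=\Phi\mathcal R$.

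By Proposition~\ref{asym}, replacing $\Phi_R$ by $\Phi$ changes the integral by $O(R)$. Comparing the behaviour at $z=0,1,\infty$ gives
\[
\Tr\Bigl(A_0+\frac{zA_1}{z-1}\Bigr)^2-(J^\emptyset,J^\emptyset)=\bigl((\theta_1,\theta_1)-(d,d)\bigr)\wp(u)=2\kappa\,\wp(u).
\]
As $\int_{\R+i\pi}\wp\,du=-1$, we obtain $R\partial_R\log\tau_R=\kappa+O(R)$. Therefore $R^{-\kappa}\tau_R$ converges, locally uniformly, to a nonzero limit $\tau$.

\smallskip\noindent\underline{\it Step 2}. The parameters $(\theta_0,\theta_1,\theta_\infty,\sigma,\zeta)$ subject to \eqref{gen} form a connected manifold. They parameterize a holomorphic family of degree zero vector bundles on $\mathbb P^1$ with logarithmic connections, and $\Phi$ exists exactly when the bundle is trivial. By \cite{Mal}, this fails on a closed analytic subset $\Sigma$, and $\Phi$ is holomorphic in the parameters outside $\Sigma$.

The subset $\Sigma$ is proper. Indeed, the map from residues to monodromy matrices is locally biholomorphic at $A_0=A_1=0$, so every monodromy near the identity is realized with small exponents.

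The functions $R^{-\kappa}\tau_R$ and $R^{-\kappa}\tau_R\Psi_R(-\infty)$ are holomorphic across $\Sigma$ and converge locally uniformly outside it. By the maximum principle they converge locally uniformly everywhere. Suppose that $\tau\ne0$ at some point. Then $\Psi(-\infty)$ extends holomorphically to this point, with determinant $1$, and so do $A_0$ and $A_1$. By continuity the resulting system has the required exponents and monodromy. Hence $\Sigma=\{\tau=0\}$.

\smallskip\noindent\underline{\it Step 3}. The function $\tau$ is holomorphic on the torus of twists. Its Laurent series converges absolutely, and its coefficients are the limits of those of $R^{-\kappa}\tau_R$. By Lemma~\ref{app} and Proposition~\ref{limit}, the coefficient of $\zeta^\bn$ is $\mathcal N_\bn(\sigma)\mathcal Z(\sigma+\bn)$. This is \eqref{kyiv}. The remaining assertions are contained in Proposition~\ref{asym}.
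\end{proof}

\begin{cor}\label{cornpt}
Consider a Fuchsian system of any rank, with any number of singular points and generic monodromy, in the setting of \cite[Section 2]{GL}. The kernel of the Fredholm determinant representing its tau function, and every term of the Young diagram expansion of this determinant, are given explicitly in terms of the monodromy by the limit of \eqref{PsiR}.
\end{cor}
\begin{proof}
By \cite[Sections 2 and 3]{GL}, these quantities are built from the kernels $\Phi(z)\Phi(z')^{-1}/(z-z')$ of the three-point systems attached to the pairs of pants. Rescale $z$, remove the traces by a scalar gauge transformation, and order the exponents. For generic monodromy each of these systems then satisfies \eqref{gen}, and Theorem B applies.
\end{proof}

\appendix
\section{Minors and Nekrasov functions}
For each $(k,i)$, the particles and holes of a balanced set $S$ form a Maya diagram. It corresponds to a Young diagram $\lambda_{k,i}$ and a charge $n_{k,i}$, the number of particles minus the number of holes. Thus balanced sets are pairs $(\bl,\bn)$ with $\bn\in\mathfrak L$, and $\mathsf m_R(S)$ is proportional to $\zeta^\bn$. Below, the contents, the weights $w_R$ and the measures $\mu^\bl$ refer to the shifted array $\sigma+\bn$. Identities of the following kind were proved at $R=0$ in \cite{GL,GIL2}.

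\begin{lemma}\label{app}
One has $\mathsf m_R(S)=\mathsf m_0(S_\bn)\,w_R(\bl)\,G_\bn(\mu^\bl,R)$, where $G_\bn$ is a tame family with $G_\bn(\cdot,0)=1$.
\end{lemma}
\begin{proof}
\underline{\it Step 1}. We show that $\mathsf m_0(S)=\mathsf m_0(S_\bn)w_0(\bl)$, where $w_0$ is \eqref{weight} with $[x]=x$ and $\mathfrak q_k=1$. Count particles with sign $+$ and holes with sign $-$. Adding a box of content $\phi$ at level $k$ changes this signed set by $\delta_{\phi+1/2}-\delta_{\phi-1/2}$. It follows that
\[
Y_l=P_l\tilde Y_l,\qquad P_l(x)=\prod_i(x-\sigma_{l,i}),\qquad \tilde Y_l(x)=\prod_{\xi=(l,i,p)\in S}\Bigl(\frac{x-\frac12-x_\xi}{x+\frac12-x_\xi}\Bigr)^{\operatorname{sgn}p}.
\]
Since $Y_k^+=Y_k\cdot(1-(x-\phi)^{-2})$, Lemma~\ref{addbox} says that adding the box multiplies $w_0$ by
\begin{equation}\label{ratio}
Y_{k-1}(\phi)\,Y_{k+1}(\phi)\big/Y_k'(\phi)^2 .
\end{equation}

In $\mathsf m_0$, the interaction with the unchanged sites contributes $(\tilde Y_{k-1}\tilde Y_{k+1}/\tilde Y_k^2)(\phi)$, with the changed site omitted from $\tilde Y_k$. There are two cases.

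If a particle or a hole moves, its weight $\omega^0$ is multiplied by $(P_{k-1}P_{k+1}/P_k^2)(\phi)$. The omitted factor of $\tilde Y_k$ vanishes at $\phi$ with derivative $\pm1$.

If a pair is created, then $\phi=\sigma_{k,i}$ and the mutual factor of the two new sites is $1$. By the identity $\Gamma(1+t)\Gamma(1-t)\cos\pi(t+\frac12)=-\pi t$, the product of their weights is $(P_{k-1}P_{k+1}/P_k'^{\,2})(\phi)$.

In both cases $\mathsf m_0$ is multiplied by \eqref{ratio}. The claim follows by induction on $|\bl|$.

\smallskip\noindent\underline{\it Step 2}. By \eqref{char}, if $H=\sum n_xe^x$ then
\[
\log(w_R/w_0)=\sum_kn_k\log\mathfrak q_k+\sum n_x\log s(Rx).
\]
Compare this with \eqref{mR}, writing $S$ as $S_\bn$ plus the contributions of the boxes. The terms quadratic in the boxes coincide, because $(e^{1/2}-e^{-1/2})(e^{-1/2}-e^{1/2})=-\mathsf S$. In the linear terms of either expression, a box at level $k$ and position $v=R\phi$ contributes
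\[
\log\mathfrak q_k+R(d_k-d_{k+1})(\log s)'(v)+O(R^2).
\]
For \eqref{mR} this uses that $S_\bn$ is balanced. The error is holomorphic in $(v,R)$ and uniform for $|\Im v|\le1$. The terms without boxes are $O(R)$. Hence $G_\bn$ is holomorphic and $|\log G_\bn(\mu,r)|\le C_\bn|r|\bigl(1+\sum_k\|\mu_k\|\bigr)$, which proves the lemma.
\end{proof}

\end{document}
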